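\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prp}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cJ}{c_{\mathrm{J}}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The sharp constant in the $N^{5/3}$ law:\\
Born's ensemble for the ground state\\ of bosonic matter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider $N$ bosonic electrons and $K$ infinitely heavy nuclei of
charge $Z\geq1$, with Coulomb interactions, and minimize the energy over
the wave function and the nuclear positions. By work of Dyson, Lenard
and Lieb, the energy of a neutral system lies between two negative
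multiples of $N^{5/3}$. We prove that it equals
$-(A+o(1))Z^{4/3}\min\{N,ZK\}^{5/3}$ as $\min\{N/Z,K\}\to\infty$,
uniformly in $Z$. The coefficient is $A=\cJ^2S^2/4$, where $-\cJ$ is the
ground state energy density of classical jellium and $S$ is a sharp
Gagliardo--Nirenberg constant. In neutral systems the electrons condense
completely into a single droplet, whose profile we determine. The proof
follows Kiessling in treating $|\psi|^2$ as a classical ensemble, with
Fisher information in the place of negative entropy. A bound on the
Fisher information per particle prevents the electrons from gaining
correlation energy on the scale of the interparticle distance. The
nuclei are under no such constraint and collect the full jellium energy.
\end{abstract}

\section{Introduction}

In 1967 Dyson and Lenard \cite{DL} proved that the binding energy of
ordinary matter is at most proportional to the number of particles. For
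this they needed the electrons to be fermions. Without the exclusion
principle they could bound the binding energy only by a multiple of
$N^{5/3}$, and Dyson \cite{Dyson} showed in the same year that matter
with bosonic electrons really does collapse. Two large lumps of it,
brought together, would release a fixed fraction of their total binding
energy.

How fast it collapses depends on the nuclei. If these are bosons of
finite mass, the energy is of order $-N^{7/5}$ \cite{Dyson,CLY}. Dyson
conjectured a formula for the coefficient, which was proved by Lieb and
Solovej \cite{LiebSolovej} and by Solovej \cite{Solovej}. If the nuclei
are infinitely heavy, as in the standard formulation of the stability of
matter problem, then the Dyson--Lenard exponent is the right one. This is
Lieb's $N^{5/3}$ law \cite{Lieb79}; see Chapter 7 of \cite{LS} for a
textbook account. The upper and lower bounds behind this law have
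different constants. To the best of our knowledge the coefficient has
remained undetermined, and it has not been shown that the energy divided
by $N^{5/3}$ has a limit.

The present paper supplies the coefficient. Let $\cE(N,K,Z)$ be the
lowest energy of $N$ bosonic electrons and $K$ static nuclei of charge
$Z$. In informal terms, we prove the following for large systems:

\smallskip
$(i)$ $\cE(N,K,Z)\sim-A\,Z^{4/3}\min\{N,ZK\}^{5/3}$.

\smallskip\noindent
If the system is neutral, then on the length scale $Z^{-2/3}N^{-1/3}$,

\smallskip
$(ii)$ all electrons condense into one wave function $\phi_*$;

$(iii)$ the empirical densities of electrons and nuclei both tend to
$\phi_*^2$;

$(iv)$ the Coulomb energy is the jellium energy of the nuclei in the
electron background.

\smallskip\noindent
Here $-A$ is the minimum, and $\phi_*$ the minimizer, of
$\int|\nabla\phi|^2-\cJ\int|\phi|^{8/3}$ on the unit sphere of $L^2(\R^3)$.
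Section 2 contains the exact statements and Section 3 the proofs. First
we explain what is taken from earlier work.

The mechanism of the collapse is Lieb's \cite{Lieb79}. He put the
electrons into a product state and spread the nuclei through the electron
cloud so that each of them neutralizes one cell. For our upper bound it
suffices to replace his arrangement by an optimal one. Such arrangements
are provided by the work of Lewin, Lieb and Seiringer \cite{LLS18,LLS19}
and of Cotar and Petrache \cite{CP1,CP2} on the uniform electron gas.

The substance of $(i)$ is the lower bound, which says that nothing better
can be done. Two things could go wrong. The electrons might avoid one
another as the nuclei do, which in a classical gas would gain an energy
of the leading order. Or the nuclei might profit from irregularities of
the electron density, about which we know only that its square root is in
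$H^1$.

We deal with the first possibility from the point of view of Kiessling
\cite{Kiessling}. He derived the Hartree theory of a single bosonic atom
(see also \cite{BL}) by regarding $|\psi|^2$ as a classical ensemble and
the kinetic energy as its Fisher information, which then does the work of
the entropy in the mean-field analysis of Messer and Spohn \cite{MS}. In
his setting the Fisher information per particle is bounded, and the
ensemble tends to a mixture of products of regular densities. The same
bound holds for bosonic matter. But the weak convergence of fixed
marginals is too coarse here, since the energy we want is smaller than
the direct Coulomb energy by a factor $N^{-2/3}$. We therefore apply the
bound to the generating functional of the whole ensemble. The outcome is
that the number of electrons in a small ball fluctuates, up to a small
error, at least as much as a Poisson variable. This gives
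Proposition~\ref{prp:electrons}. The inequality in that proposition can
also be deduced, with a better exponent, from the much harder theorem of
Conlon, Lieb and Yau \cite{CLY}; only its proof is offered as new.

The second possibility is excluded by Proposition~\ref{prp:nuclei}, a
lower bound on the jellium energy in a rough background. It has the sharp
constant and holds for any number of nuclei. For regular backgrounds,
related asymptotics are in \cite{RS,CP2}. Our proof uses sliding
localization in the tradition of \cite{CLY,Gregg,GS}, and decompositions
of radial kernels into overlaps of balls, as in \cite{FdL,HS}.

One limitation should be mentioned at the outset. The jellium constant
$\cJ$ is not known in closed form. It is conjectured to be the Madelung
constant of the body-centered cubic lattice, and the known bounds on it
leave an uncertainty of less than one percent in $A$. We neither assume
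nor prove that the nuclei form a crystal.

\section{Statement of results}

We define the ground state energy in subsection 2.1. Subsection 2.2
contains the theorem on the energy, and subsection 2.3 the theorem on the
states.

\subsection{The $N$-body variational principle}

In units where $\hbar^2/2m=1$ and the electron has charge $-1$, the
Hamiltonian for distinct nuclear positions $R=(R_1,\dots,R_K)$ is
\begin{equation}
H_R=\sum_{i=1}^N\Big(-\Delta_i-\sum_{k=1}^K\frac{Z}{|x_i-R_k|}\Big)
+\sum_{i<j}\frac1{|x_i-x_j|}+\sum_{k<l}\frac{Z^2}{|R_k-R_l|}.
\end{equation}
The charge $Z\geq1$ need not be an integer. Let $\cQ(\Psi,R)$ be the
quadratic form of $H_R$ on the permutation-symmetric functions in
$H^1(\R^{3N})$, and put
\begin{equation}
\cE_R(N)=\inf_{\|\Psi\|_2=1}\cQ(\Psi,R),\qquad
\cE(N,K,Z)=\inf_R\cE_R(N).
\end{equation}
Surplus particles can be sent to infinity, so $\cE$ is non-increasing in
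$N$ and in $K$. We shall use Lieb's ionization bound \cite{Lieb84}, which
does not depend on the statistics of the electrons:

\medskip\noindent
\textbf{(F1)} If $N\geq 2ZK+K$, then $\cE_R(N)=\cE_R(N-1)$ for every $R$.

\subsection{The Hartree--jellium approximation}

Write $D(f,g)=\frac12\iint f(x)g(y)|x-y|^{-1}\dd x\dd y$. The jellium
energy of unit point charges at $R$ in a background $\rho\geq0$ is
\begin{equation}\label{eq:J}
J(\rho,R)=\sum_{k<l}\frac1{|R_k-R_l|}
-\sum_k\int\frac{\rho(x)}{|x-R_k|}\dd x+D(\rho,\rho).
\end{equation}
Two facts about it are taken from the literature.

\medskip\noindent
\textbf{(F2)} Let $B$ be a closed ball of volume $k\in\mathbb{N}$, and let
$J_k$ be the minimum of $J(\one_B,R)$ over $k$ points in $B$. Then
$J_k/k$ has a limit $-\cJ$ as $k\to\infty$ \cite{LN}.

\medskip\noindent
\textbf{(F3)} Let $p$ be a continuous probability density with compact
support. For each $k$ there is a probability measure on $\R^{3k}$, with
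all one-point marginals equal to $p$, such that as $k\to\infty$
\begin{equation}\label{eq:UEG}
\E\sum_{i<j}\frac1{|R_i-R_j|}
=k^2D(p,p)-\cJ\,k^{4/3}\int p^{4/3}+o(k^{4/3}).
\end{equation}
This was proved in \cite{LLS18,CP1} with the constant of the uniform
electron gas, and in \cite{CP2,LLS19} that constant was shown to be the
one in (F2). It is known that $1.4442\leq\cJ\leq1.4508$ \cite{LN,LLS19}.

\medskip
Let $S$ be the best constant in the Gagliardo--Nirenberg inequality
\begin{equation}\label{eq:GN}
\int_{\R^3}|\phi|^{8/3}\leq S\,\|\nabla\phi\|_2\,\|\phi\|_2^{5/3},
\end{equation}
and define
\begin{equation}
\mathfrak e(\phi)=\int|\nabla\phi|^2-\cJ\int|\phi|^{8/3},\qquad
A=\tfrac14\,\cJ^2S^2 .
\end{equation}
Optimizing over dilations gives $\inf_{\|\phi\|_2=1}\mathfrak e(\phi)=-A$.

\begin{thm}\label{thm:energy} (The sharp $N^{5/3}$ law.)

\noindent
Along any sequence of triples $(N,K,Z)$ with $Z\geq1$ and
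$n:=\min\{N/Z,K\}\to\infty$,

\smallskip
$(i)$\quad
$\displaystyle\frac{\cE(N,K,Z)}{Z^{4/3}\min\{N,ZK\}^{5/3}}
=\frac{\cE(N,K,Z)}{Z^3n^{5/3}}\longrightarrow-A$.
\end{thm}

\begin{rem}
A Gaussian in \eqref{eq:GN} gives $S\geq0.2992$, and hence $A\geq0.0466$.
\end{rem}

\begin{rem}
The factor $Z^3$ is familiar from the single bosonic atom
\cite{BL,Kiessling}. Such an atom lowers its energy at the leading order
by accepting about $21\%$ more electrons than neutrality requires.
Theorem~\ref{thm:energy} shows that this effect disappears when there are
many nuclei.
\end{rem}

\subsection{Born's statistical ensemble}

The following is standard \cite{CL,GNN,Kwong}.

\medskip\noindent
\textbf{(F4)} Up to translations, $\mathfrak e$ has exactly one
nonnegative minimizer $\phi_*$ of unit norm. It is positive and bounded,
vanishes at infinity, and solves
$-\Delta\phi_*-\frac43\cJ\phi_*^{5/3}=-\omega\phi_*$ with $\omega>0$.
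Every minimizing sequence of nonnegative functions converges to $\phi_*$
in $H^1$ after suitable translations.

\medskip\noindent
Stationarity under dilations gives $\int|\nabla\phi_*|^2=A$ and
$\cJ\int\phi_*^{8/3}=2A$.

We measure lengths in units of $L=(Zn^{1/3})^{-1}$ and set
\begin{equation}
\psi(x)=L^{3N/2}\Psi(Lx),\qquad r_k=R_k/L .
\end{equation}
Born's ensemble is the probability density $P=|\psi|^2$ on $\R^{3N}$.
Its one-point marginal is denoted by $p$, its expectation by $\E$, and
its indirect Coulomb energy by
\begin{equation}
X(P)=\E\sum_{i<j}\frac1{|x_i-x_j|}-N^2D(p,p).
\end{equation}

\begin{thm}\label{thm:states} (The condensed droplet.)

\noindent
Let $Z\geq1$, $K\to\infty$ and $N/(ZK)\to1$. Suppose that $\|\Psi\|_2=1$
and $\cQ(\Psi,R)=\cE(N,K,Z)+o(Z^3n^{5/3})$. Then, after a suitable common
translation of electrons and nuclei:

\smallskip
$(ii)$ For each fixed $j$, the $j$-body density matrix of $\psi$,
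normalized to trace one, converges in trace norm to
$|\phi_*^{\otimes j}\rangle\langle\phi_*^{\otimes j}|$. In particular the
$j$-point marginal of $P$ converges to $(\phi_*^2)^{\otimes j}$ in $L^1$.

\smallskip
$(iii)$ For every bounded continuous $f$,
\[
\frac1N\sum_if(x_i)\to\int f\phi_*^2\ \text{ in probability},\qquad
\frac1K\sum_kf(r_k)\to\int f\phi_*^2 .
\]

$(iv)$ $\int|\nabla_1\psi|^2\to A$, $\ n^{-4/3}J\big(\frac NZp,r\big)\to-2A$,
and $\ n^{-4/3}Z^{-2}X(P)\to0$.
\end{thm}

\section{Proofs of the Theorems}

Below, $C$ denotes universal constants and $C_\eps$ constants that depend
only on $\eps$. We write $B(z,s)$ for the closed ball with center $z$ and
radius $s$, and $B_s=B(0,s)$.

\subsection{Proof of Theorem \ref{thm:energy}}

\subsubsection{Ensemble reformulation}

For a symmetric probability density $P$ on $\R^{3N}$ with
$\sqrt P\in H^1$, let
\begin{equation}
t(P)=\frac1{4N}\int|\nabla\ln P|^2P=\int|\nabla_1\sqrt P|^2 .
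\end{equation}
This is one quarter of the Fisher information per particle. The
superadditivity of Fisher information \cite{Carlen}, or equivalently here
the Hoffmann-Ostenhof inequality, gives the first of the two bounds
\begin{equation}\label{eq:super}
t(p)\leq t(P)\leq t_\psi:=\int|\nabla_1\psi|^2 ,
\end{equation}
where $P=|\psi|^2$. The second is $|\nabla|\psi||\leq|\nabla\psi|$.
With $M=N/Z$ and $\kappa=M/n\geq1$, adding and subtracting $N^2D(p,p)$
yields the identity
\begin{equation}\label{eq:split}
\frac{\cQ(\Psi,R)}{Z^3n^{5/3}}
=\kappa\,t_\psi+n^{-4/3}J(Mp,r)+n^{-4/3}Z^{-2}X(P).
\end{equation}

We record some consequences of $t(p)\leq1$. Since
$\nabla p=2\sqrt p\,\nabla\sqrt p$, the Sobolev and H\"older inequalities
give
\begin{equation}\label{eq:basic}
\|p\|_2+\|p\|_3+\|\nabla p\|_1+\|\nabla p\|_{3/2}\leq C .
\end{equation}
As $\|f\|_2^2\leq\|f\|_{3/2}\|f\|_3$, it follows that
\begin{equation}\label{eq:modulus}
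\|p(\cdot+h)-p\|_2^2\leq C|h| .
\end{equation}
We also need the elementary formula
\begin{equation}\label{eq:overlap}
\frac1{|B_s|}\int\one_{B(z,s)}(x)\one_{B(z,s)}(y)\dd z
=1-\frac{3|x-y|}{4s}+\frac{|x-y|^3}{16s^3}
\end{equation}
for $|x-y|\leq2s$. The left side vanishes for $|x-y|\geq2s$.

\subsubsection{The correlation energy of the electrons}

The Lieb--Oxford inequality would give $X(P)\geq-CN^{4/3}\sqrt{t(P)}$,
which is of the same order as the main term in \eqref{eq:split} when $Z$
is fixed. The Fisher information of the full ensemble allows us to lower
the exponent.

\begin{prp}\label{prp:electrons}
Every symmetric probability density $P$ on $\R^{3N}$ with
$\sqrt P\in H^1$ satisfies
\[
X(P)\geq-C\,N^{9/7}\sqrt{t(P)} .
\]
\end{prp}

\noindent\textit{Proof of Proposition \ref{prp:electrons}:}

\noindent
Both sides scale as an inverse length, so we may take $t(P)=1$. Then
\eqref{eq:basic} holds, and $\|\nabla_1P\|_1\leq2$ by the
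Cauchy--Schwarz inequality.

For a radius $s>0$, let $\nu(z)$ be the number of electrons in $B(z,s)$
and let $\mu=\E\nu=Np*\one_{B_s}$. Integration of \eqref{eq:overlap} gives
the Fefferman--de la Llave formula
\[
\frac1{|x-y|}=\frac1\pi\int_0^\infty\frac{\dd s}{s^5}
\int\one_{B(z,s)}(x)\one_{B(z,s)}(y)\dd z .
\]
Therefore
\begin{equation}\label{eq:XFdL}
X(P)=-\frac1{2\pi}\int_0^\infty\frac{U(s)}{s^5}\dd s,\qquad
U(s)=\int\big(\mu^2-\E[\nu(\nu-1)]\big)\dd z .
\end{equation}
Since $\E[\nu(\nu-1)]\geq\max\{0,\mu^2-\mu\}$, we have the two simple
bounds
\begin{equation}\label{eq:trivial}
U(s)\leq CN^2s^6,\qquad U(s)\leq CNs^3 .
\end{equation}
They must be improved near $s=N^{-1/3}$.

Let $s\leq a\leq1$ and $0<\theta\leq\frac12$. Put
\[
\eta=\frac{\one_{B_a}}{|B_a|},\qquad u=\theta\one_{B_s},\qquad
v=u*\eta,\qquad \bar\mu=\mu*\eta .
\]
Then $0\leq v\leq\beta:=\theta(s/a)^3\leq\frac12$. Consider the
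generating functional
\[
G_u(z)=\E\prod_{i=1}^N\big(1-u(x_i-z)\big),
\]
and define $G_v$ in the same way.

We pass from $G_u$ to $G_v$ by changing one factor at a time. When the
$i$-th factor is changed, the product of the others lies in $[0,1]$ and
does not depend on $x_i$. By the symmetry of $P$, and with
$Y=(x_2,\dots,x_N)$,
\[
|G_u(z)-G_v(z)|\leq N\int\big|\big((v-u)*P(\cdot,Y)\big)(z)\big|\dd Y .
\]
For $f\in W^{1,1}(\R^3)$ we have
$\|(v-u)*f\|_1\leq\|u\|_1\|\eta*f-f\|_1\leq\|u\|_1\,a\,\|\nabla f\|_1$.
Hence
\begin{equation}\label{eq:gen}
\int|G_u-G_v|\dd z\leq2N\theta|B_s|\,a .
\end{equation}
This is the step that uses the Fisher information of one electron
conditioned on all the others.

Next, $G_u=\E(1-\theta)^\nu$, so Bonferroni's inequality gives
\begin{equation}\label{eq:Gu}
G_u\leq1-\theta\mu+\tfrac12\theta^2\,\E[\nu(\nu-1)] .
\end{equation}
On the other hand $\ln(1-v)\geq-(1+\beta)v$ and
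$\E\sum_iv(x_i-z)=\theta\bar\mu(z)$. By Jensen's inequality and
$e^{-x}\geq1-x+\frac12x^2-\frac16x^3$,
\begin{equation}\label{eq:Gv}
G_v\geq e^{-(1+\beta)\theta\bar\mu}
\geq1-(1+\beta)\theta\bar\mu+\tfrac12\theta^2\bar\mu^2-\theta^3\bar\mu^3 .
\end{equation}
We subtract \eqref{eq:Gv} from \eqref{eq:Gu} and integrate over $z$. The
terms $\theta\mu$ and $\theta\bar\mu$ cancel, because
$\int\mu=\int\bar\mu=N|B_s|$. With \eqref{eq:gen} we obtain
\[
\int\E[\nu(\nu-1)]\dd z\geq\int\bar\mu^2-2\Big(\frac sa\Big)^3N|B_s|
-2\theta\int\bar\mu^3-\frac{4a}\theta N|B_s| .
\]
Write $y=Ns^3$. By \eqref{eq:basic} and Young's inequality,
$\int\bar\mu^3\leq Cy^3$ and
\[
\int(\mu^2-\bar\mu^2)\leq\|\mu-\bar\mu\|_{3/2}\|\mu+\bar\mu\|_3\leq Cay^2 .
\]
Thus $U(s)\leq C\big(y(s/a)^3+\theta y^3+ay/\theta+ay^2\big)$. If
$y\geq2\sqrt a$, we may choose $\theta=\sqrt a/y$, and then
\begin{equation}\label{eq:middle}
U(s)\leq Cs^6\big(Na^{-3}+N^2\sqrt a\big).
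\end{equation}

Now take $a=N^{-2/7}$ and define $s_0$ by $Ns_0^3=2\sqrt a$. We use the
first bound in \eqref{eq:trivial} for $s\leq s_0$, the second for
$s\geq a$, and \eqref{eq:middle} for the remaining $s$, if there are any.
Then \eqref{eq:XFdL} gives
\[
-X(P)\leq C\big(N^2s_0^2+N/a+N^2a^{5/2}\big)
\leq C\big(N^{26/21}+N^{9/7}\big)\leq CN^{9/7}.
\]
\qed

\subsubsection{The correlation energy of the nuclei}

We begin with a single ball, where no neutrality is assumed.

\begin{lem}\label{lem:ball}
Let $0<\eps\leq1$, let $B$ be a ball of radius $s$, and let
$0\leq\rho\in L^2(B)$. Put
\[
m=\int_B\rho,\qquad\bar\rho=m/|B|,\qquad
d=s^{3/2}\|\rho-\bar\rho\|_{L^2(B)} .
\]
Then for every finite set $R\subset B$,
\[
J(\rho\one_B,R)\geq-(\cJ+\eps)\int_B\rho^{4/3}
-\frac{C_\eps}s\big(m+d+md+d^2\big).
\]
\end{lem}

\noindent\textit{Proof of Lemma \ref{lem:ball}:}

\noindent
Let $k$ be the number of points and $J^0=J(\bar\rho\one_B,R)$. By the
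Cauchy--Schwarz inequality, the potential of $(\rho-\bar\rho)\one_B$ is
bounded on $B$ by $\sqrt{8\pi}\,d/s\leq6d/s$. Its self-energy is
nonnegative. Hence
\begin{equation}\label{eq:flatten}
sJ(\rho\one_B,R)\geq sJ^0-6kd-6md .
\end{equation}
The points are at most $2s$ apart, and the potential of $\bar\rho\one_B$
is at most $3m/(2s)$. So
\begin{equation}\label{eq:crude}
sJ^0\geq\tfrac14k(k-1)-\tfrac32km .
\end{equation}
For integers $k\geq0$ and real $y\geq0$ we have
\begin{equation}\label{eq:ky}
\tfrac18k(k-1)-ky\geq-y-2y^2 .
\end{equation}
By (F2) there is $m_\eps\geq1$ such that $J_j\geq-(\cJ+\eps)j$ for all
$j\geq m_\eps$. We distinguish three cases.

If $m\leq m_\eps$, the claim follows from
\eqref{eq:flatten}--\eqref{eq:ky} with $y=\frac32m+6d$.

If $m>m_\eps$ and $k\geq13m$, then $\frac18k(k-1)\geq\frac32km$, and the
claim follows from \eqref{eq:flatten}--\eqref{eq:ky} with $y=6d$.

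Finally let $m>m_\eps$ and $k<13m$, so that $6kd\leq78md$. The assertion
is invariant under dilations that preserve $m$. We may therefore assume
$\bar\rho=1$, which means $|B|=m$. We complete the system to a neutral
one. Let $k'=\max\{k,\lceil m\rceil\}$, and let $B'$ be the concentric
ball of volume $k'$, with radius $s'$. Extend the background to $B'$, and
add $k'-k$ independent random points, distributed according to the
uniform probability measure $\sigma$ on $\partial B$. The mean added
charge is
\[
\xi=(k'-k)\sigma-\one_{B'\setminus B}.
\]
By Newton's theorem its potential on $B$ is the constant
$2D(\sigma,\xi)$. The mean energy of the added charges among themselves
is at most $D(\xi,\xi)$. The original system has net charge $Q=k-m$, and
$D(\sigma,\sigma)=1/(2s)$. Consequently
\[
J_{k'}\leq J^0+2QD(\sigma,\xi)+D(\xi,\xi)
=J^0+D(Q\sigma+\xi,Q\sigma+\xi)-\frac{Q^2}{2s}.
\]
The measure $Q\sigma+\xi=(k'-m)\sigma-\one_{B'\setminus B}$ is radial and
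neutral. The charge that it places within a given radius lies in
$[0,k'-m]$, and is zero unless that radius is in $[s,s']$. Its Coulomb
energy is therefore at most $\frac12(k'-m)^2(1/s-1/s')$. If $k\geq m$,
then $k'-m=Q$ and $s'\leq3s$. If $k<m$, then $k'-m<1$. In both cases
\[
sJ^0\geq sJ_{k'}+\tfrac16Q_+^2-\tfrac12 .
\]
Since $m_\eps\leq k'\leq m+1+Q_+$ and $s\leq m^{1/3}$, we arrive at
\[
sJ^0\geq-(\cJ+\eps)s(m+1+Q_+)+\tfrac16Q_+^2-\tfrac12
\geq-(\cJ+\eps)sm-Cm .
\]
By Jensen's inequality $m=\int_B\bar\rho^{4/3}\leq\int_B\rho^{4/3}$.
Together with \eqref{eq:flatten}, this proves the claim. \qed

\medskip
To state the global bound, let
$\gamma_\ell(x)=e^{-|x|/\ell}/(4\pi\ell^2|x|)$. This is a probability
density with Fourier transform $(1+\ell^2|\xi|^2)^{-1}$.

\begin{prp}\label{prp:nuclei}
Let $0<\eps\leq1$ and $M\geq1$, and let $p$ be a probability density with
$t(p)\leq t$. For any number $K$ of distinct points $R_1,\dots,R_K$,
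\begin{equation}\label{eq:nuclei}
J(Mp,R)\geq\Lambda-(\cJ+\eps)M^{4/3}\int p^{4/3}-C_\eps M^{9/7}\sqrt t
\end{equation}
holds with $\Lambda=0$. If $K\leq3M$, it also holds with
\begin{equation}\label{eq:Lambda}
\Lambda=D(\gamma_\ell*\zeta,\gamma_\ell*\zeta),\qquad
\zeta=\sum_k\delta_{R_k}-Mp,\qquad\ell=M^{-2/7}t^{-1/2}.
\end{equation}
\end{prp}

\noindent\textit{Proof of Proposition \ref{prp:nuclei}:}

\noindent
By scaling we may take $t=1$, so that $\ell=M^{-2/7}\leq1$. Put
$\rho=Mp$. Let $g(s)=\frac43s(1+2s)e^{-2s}$, a probability density on
$(0,\infty)$. For $b>0$ and a function $F$ of balls, define
\[
[F]_s=\frac1{|B_s|}\int F(B(z,s))\dd z,\qquad
\langle F\rangle_b=\int_0^\infty[F]_s\,b\,g(bs)\dd s .
\]
We claim that
\begin{equation}\label{eq:exp}
\langle\one_B(x)\one_B(y)\rangle_b=e^{-b|x-y|}.
\end{equation}
It suffices to check this for $b=1$. By \eqref{eq:overlap}, the left side
is a function of $\lambda=|x-y|$ that vanishes at infinity and has second
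derivative
\[
\frac{3\lambda}8\int_{\lambda/2}^\infty\frac{g(s)}{s^3}\dd s
=\frac\lambda2\int_{\lambda/2}^\infty
\Big(\frac1{s^2}+\frac2s\Big)e^{-2s}\dd s=e^{-\lambda}.
\]
This proves \eqref{eq:exp}.

Now split the Coulomb kernel as
\[
\frac1{|x|}=\frac{e^{-|x|/\ell}}{|x|}+W(x),\qquad
W(x)=\int_0^{1/\ell}e^{-b|x|}\dd b .
\]
Let $J_W$ be defined as in \eqref{eq:J}, with $W$ in place of the Coulomb
kernel. By \eqref{eq:exp},
\begin{equation}\label{eq:slide}
J(\rho,R)=J_W(\rho,R)+\big\langle J(\rho\one_B,R\cap B)\big\rangle_{1/\ell}.
\end{equation}

\emph{The long-range part.} Let $k$ be the number of points in the ball
$B$ and $m=\int_B\rho$. Using \eqref{eq:exp} once more,
\[
J_W=\frac12\int_0^{1/\ell}\big\langle(k-m)^2-k\big\rangle_b\dd b .
\]
We have $(k-m)^2-k\geq-2m$. This is clear for $k=0$, and for $k\geq1$ the
difference of the two sides is $(k-1-m)^2+k-1$. Since
$\langle m\rangle_b=M$, it follows that $J_W\geq-M/\ell=-M^{9/7}$,
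whatever the value of $K$.

Alternatively, $W(0)=1/\ell$ and
$\widehat W(\xi)=4\pi|\xi|^{-2}(1+\ell^2|\xi|^2)^{-1}$, so that
\[
J_W=\frac12\iint W(x-y)\dd\zeta(x)\dd\zeta(y)-\frac K{2\ell}
\geq D(\gamma_\ell*\zeta,\gamma_\ell*\zeta)-\frac K{2\ell}.
\]
For $K\leq3M$ we have $K/(2\ell)\leq\frac32M^{9/7}$. In either case,
$J_W\geq\Lambda-CM^{9/7}$.

\emph{The short-range part.} We apply Lemma~\ref{lem:ball} in each ball.
Its main term averages to $-(\cJ+\eps)\int\rho^{4/3}$. For the error
terms, $[m]_s=M$, and \eqref{eq:basic} and \eqref{eq:modulus} give
\[
[m^2]_s\leq|B_s|\,\|\rho\|_2^2\leq CM^2s^3,\qquad
[d^2]_s\leq s^3\!\sup_{|h|\leq2s}\|\rho(\cdot+h)-\rho\|_2^2\leq CM^2s^4 .
\]
Hence $[md]_s\leq CM^2s^{7/2}$. The embedding $H^1(B)\subset L^4(B)$
yields
\[
d\leq s^{3/2}\|\sqrt\rho\|_{L^4(B)}^2
\leq C\int_B\big(\rho+s^2|\nabla\sqrt\rho|^2\big),
\]
so $[d]_s\leq CM(1+s^2)$. Because $g(s)/s$ is integrable and $g$ decays
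exponentially,
\[
\Big\langle\frac{m+d+md+d^2}s\Big\rangle_{1/\ell}
\leq C\big(M/\ell+M\ell+M^2\ell^{5/2}+M^2\ell^3\big)\leq CM^{9/7}.
\]
Inserting both parts in \eqref{eq:slide} gives \eqref{eq:nuclei}. \qed

\subsubsection{The lower bound}\label{sec:lower}

If $N\geq2ZK+K$, then by (F1) we may replace $N$ by the largest integer
below $2ZK+K$. This changes neither $\cE$ nor $n$. So we may assume that
$M\leq3K$, and hence $1\leq\kappa\leq3$. It is enough to consider pairs
$(\Psi,R)$ with $\cQ(\Psi,R)\leq0$.

Put $q=\kappa p$ and $\tau=\kappa t_\psi$. By \eqref{eq:super},
$\int|\nabla\sqrt q|^2\leq\tau$. Since $Z\geq1$,
Proposition~\ref{prp:electrons} gives
\begin{equation}\label{eq:Xsmall}
n^{-4/3}Z^{-2}X(P)\geq-Cn^{-4/3}M^{9/7}\sqrt\tau\geq-Cn^{-1/21}\sqrt\tau .
\end{equation}
We first use Proposition~\ref{prp:nuclei} with $\eps=1$, $t=\tau$ and
$\Lambda=0$. Then \eqref{eq:split}, \eqref{eq:Xsmall} and \eqref{eq:GN}
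imply $0\geq\tau-C\sqrt\tau$. Thus $\tau\leq t_0$ for a universal
constant $t_0$.

We now use Proposition~\ref{prp:nuclei} again, with $t=t_0$ and arbitrary
$\eps$. The result is
\begin{equation}\label{eq:master}
\frac{\cQ(\Psi,R)}{Z^3n^{5/3}}\geq\tau-(\cJ+\eps)\int q^{4/3}
+n^{-4/3}\Lambda-C_\eps n^{-1/21}.
\end{equation}
Here $\Lambda=0$ is always allowed. If $K\leq3M$ we may take
\eqref{eq:Lambda}, for the rescaled points $r_k$ and with
$\ell\leq Cn^{-2/7}$. In that case \eqref{eq:master} and \eqref{eq:GN}
show that $\Lambda\leq Cn^{4/3}$. By Plancherel's theorem,
$|\int\chi f|\leq\|\nabla\chi\|_2D(f,f)^{1/2}$. We obtain the approximate
neutrality
\begin{equation}\label{eq:neutral}
\Big|\int\chi\;\gamma_\ell*\Big(\frac1n\sum_k\delta_{r_k}-q\Big)\Big|
\leq Cn^{-1/3}\|\nabla\chi\|_2,\qquad\chi\in H^1(\R^3).
\end{equation}

We claim that for each fixed $\alpha>0$,
\begin{equation}\label{eq:claim}
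\int q^{4/3}\leq S\sqrt\tau+8\alpha^{2/3}+o(1)
\end{equation}
as $n\to\infty$, uniformly over the states under consideration. If
$M\leq K$, then $\int q=1$ and this follows from \eqref{eq:GN}.

If $M>K$, then $n=K$, and we must show that the surplus electrons do not
contribute. Apply \eqref{eq:neutral} to $\chi=\min\{\sqrt q/\alpha,1\}$.
This function satisfies $0\leq\chi\leq1$ and
$\|\nabla\chi\|_2\leq C/\alpha$. Moreover
$\|q-\gamma_\ell*q\|_1\leq C\ell\|\nabla q\|_1\leq C\ell$. Hence
\[
\int\chi q\leq1+C\alpha^{-1}n^{-1/3}+C\ell=1+o(1).
\]
The function $\varphi=(\sqrt q-\alpha)_+$ therefore satisfies
$\int\varphi^2\leq\int\chi q\leq1+o(1)$ and
$\int|\nabla\varphi|^2\leq\tau$. Pointwise,
\[
q^{4/3}-\varphi^{8/3}\leq\tfrac83\,q^{5/6}\min\{\sqrt q,\alpha\}
\leq\tfrac83\,\alpha^{2/3}q .
\]
As $\int q\leq3$, inequality \eqref{eq:GN} for $\varphi$ proves
\eqref{eq:claim}.

Inserting \eqref{eq:claim} in \eqref{eq:master} and minimizing over
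$\tau$, we find
\[
\liminf\frac{\cE(N,K,Z)}{Z^3n^{5/3}}
\geq-\tfrac14(\cJ+\eps)^2S^2-8(\cJ+\eps)\alpha^{2/3}.
\]
Letting $\alpha$ and $\eps$ tend to zero gives the lower bound $-A$.

\subsubsection{The upper bound}

Fix $0\leq\phi\in C_c^\infty(\R^3)$ with $\|\phi\|_2=1$, and let
$p=\phi^2$. Put
\[
k=\lfloor n\rfloor\leq K,\qquad N'=\lfloor Zk\rfloor\leq N,\qquad M'=N'/Z .
\]
Then $|M'-k|\leq1$. If the $k$ points $r$ are distributed as in
\eqref{eq:UEG}, then
\[
\E\,J(M'p,r)=(k-M')^2D(p,p)-\cJ k^{4/3}\int p^{4/3}+o(k^{4/3}).
\]
Choose a configuration of distinct points whose energy does not exceed
this mean. For the $N'$ electrons take $\psi=\phi^{\otimes N'}$, which
has $X(P)=-N'D(p,p)\leq0$. We keep the length unit $L=(Zn^{1/3})^{-1}$.
The computation \eqref{eq:split}, with $M'$ in place of $M$, and the
monotonicity of $\cE$ give
\[
\frac{\cE(N,K,Z)}{Z^3n^{5/3}}\leq\frac{\cE(N',k,Z)}{Z^3n^{5/3}}
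\leq\frac{M'}n\int|\nabla\phi|^2-\cJ\int\phi^{8/3}+o(1)
=\mathfrak e(\phi)+o(1).
\]
The error term does not depend on $Z$. By density, the infimum of
$\mathfrak e$ over these $\phi$ is $-A$.

Theorem \ref{thm:energy} is proved. \qed

\subsection{Proof of Theorem \ref{thm:states}}

By Theorem \ref{thm:energy}, $\cQ(\Psi,R)/(Z^3n^{5/3})\to-A$. Also
$\kappa\to1$ and $K/n\to1$. So eventually $\cQ\leq0$, $M\leq3K$ and
$K\leq3M$, and the estimates \eqref{eq:Xsmall}--\eqref{eq:neutral} apply.
In particular $t_\psi$ and $\int p^{4/3}$ are bounded. Since $\eps$ is
arbitrary in \eqref{eq:master},
\[
\limsup\Big(\mathfrak e(\sqrt p)+\big(t_\psi-t(p)\big)\Big)\leq-A .
\]
But $\mathfrak e(\sqrt p)\geq-A$, and $t_\psi\geq t(p)$ by
\eqref{eq:super}. Thus $\sqrt p$ is a minimizing sequence and
$t_\psi-t(p)\to0$. In other words, superadditivity is asymptotically an
equality. By (F4) we can translate so that
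\begin{equation}\label{eq:conv}
\sqrt p\to\phi_*\ \text{ in }H^1,\qquad
t_\psi\to\int|\nabla\phi_*|^2=A .
\end{equation}

\subsubsection{Condensation}

The operator $h=-\Delta-\frac43\cJ\phi_*^{2/3}$ has essential spectrum
$[0,\infty)$, and it has the positive eigenfunction $\phi_*$ with
eigenvalue $-\omega<0$. This eigenvalue is therefore the lowest one, and
it is simple and isolated. Hence $h+\omega\geq\delta(1-\Pi)$ for some
$\delta>0$, where $\Pi$ is the projection onto $\phi_*$. Let $h_i$ and
$\Pi_i$ act on the $i$-th particle. By \eqref{eq:conv},
\[
\delta\,\langle\psi,(1-\Pi_1)\psi\rangle
\leq\langle\psi,(h_1+\omega)\psi\rangle
=t_\psi-\tfrac43\cJ\int\phi_*^{2/3}p+\omega\longrightarrow0 .
\]
Since $1-\Pi_1\cdots\Pi_j\leq\sum_{i\leq j}(1-\Pi_i)$, the $j$-body
density matrix $\Gamma^{(j)}$ satisfies
$\langle\phi_*^{\otimes j},\Gamma^{(j)}\phi_*^{\otimes j}\rangle\to1$.
For a positive operator of trace one, this implies convergence in trace
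norm to the projection onto $\phi_*^{\otimes j}$. This proves $(ii)$.

\subsubsection{Densities and energies}

By $(ii)$ for $j=1$ and $j=2$, the mean of $N^{-1}\sum_if(x_i)$ tends to
$\int f\phi_*^2$ and its variance tends to zero. This is the first half
of $(iii)$.

For the nuclei, apply \eqref{eq:neutral} to $\chi\in C_c^\infty$. Since
$\gamma_\ell*\chi\to\chi$ uniformly and $q\to\phi_*^2$ in $L^1$, we get
$K^{-1}\sum_k\chi(r_k)\to\int\chi\phi_*^2$. The limit is a probability
measure, so the convergence extends to all bounded continuous functions.

Lastly, consider the three terms on the right of \eqref{eq:split}. Their
sum tends to $-A$, and the first tends to $A$. By
Proposition~\ref{prp:nuclei} and \eqref{eq:conv}, the lower limit of the
second is at least $-\cJ\int\phi_*^{8/3}=-2A$. By \eqref{eq:Xsmall}, the
lower limit of the third is at least $0$. Both must therefore converge to
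these values, which is $(iv)$. \qed

\section{Concluding remarks}

The $N^{5/3}$ law now has an asymptotic formula of the same kind as
Dyson's formula for the $N^{7/5}$ law. In both cases a condensate
balances its kinetic energy against a local correlation energy. For
Dyson's gas that energy is Foldy's, proportional to $\rho^{5/4}$. For
static nuclei it is the classical jellium energy, proportional to
$\rho^{4/3}$. Another collapse law for bosons that is governed by a
Gagliardo--Nirenberg constant has recently been proved by Frank and
Seiringer \cite{FS}, for point interactions in the plane.

The two laws are also related on the technical level. Apply the bound of
\cite{CLY} to two independent copies of the ensemble $P$ that carry
opposite charges, and optimize over dilations. This gives
Proposition~\ref{prp:electrons} with $6/5$ in place of $9/7$; compare
\cite{BFL}. For Theorem~\ref{thm:energy} any exponent below $4/3$ is
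enough, and for this the Fisher information of Born's ensemble suffices.

We close with two questions that we have not settled; the orders of
magnitude quoted in them are heuristic. The first concerns the remainder
in Theorem~\ref{thm:energy}. For fixed $Z$, Foldy's energy evaluated on
the droplet is of order $N^{3/2}$. To isolate such a term one would need
much finer control of jellium in a varying background than we have used.

The second concerns nuclei of large but finite mass $\mathfrak m$. Their
zero-point energy in the droplet should be of order
$N^2\mathfrak m^{-1/2}$. This suggests that the passage from the
$N^{7/5}$ law to the $N^{5/3}$ law is completed at
$\mathfrak m\sim N^{2/3}$, and that in this regime the term
$-\cJ\rho^{4/3}$ is replaced by the energy density of quantum jellium.

\end{document}
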